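\documentclass[12pt,leqno,a4paper]{amsart}
\usepackage{amssymb}

\newcommand{\FF}{{\mathbb{F}}}
\newcommand{\bk}{{\mathbf{k}}}
\newcommand{\bC}{{\mathbf{C}}}
\newcommand{\bG}{{\mathbf{G}}}
\newcommand{\bH}{{\mathbf{H}}}
\newcommand{\bK}{{\mathbf{K}}}
\newcommand{\fA}{{\mathfrak{A}}}
\newcommand{\fS}{{\mathfrak{S}}}
\newcommand{\cE}{{\mathcal{E}}}
\newcommand{\cF}{{\mathcal{F}}}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Out}{Out}
\DeclareMathOperator{\Irr}{Irr}
\DeclareMathOperator{\IBr}{IBr}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Br}{Br}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\sr}{sr}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\PSL}{PSL}
\DeclareMathOperator{\PSU}{PSU}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\PSp}{PSp}
\DeclareMathOperator{\GO}{GO}
\newcommand{\tw}[1]{{}^{#1}\!}
\let\eps=\epsilon
\let\ga=\gamma
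\let\la=\lambda
\let\om=\omega
\let\Om=\Omega

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem*{thmA}{Theorem 1}
\newtheorem*{conjA}{Conjecture}

\begin{document}

\title[Number of simple modules in blocks]{On the number of simple modules\\
 in blocks of finite groups}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
Malle and Robinson conjectured that a $p$-block of a finite group has at most
$p^r$ simple modules, where $r$ is the sectional rank of its defect groups. We
prove this for all blocks of all finite groups when $p\ge5$, and for principal
blocks at every prime. Using the recent proof of the blockwise Alperin weight
conjecture, we reduce the problem to a condition on quasi-simple groups and
their automorphisms. We then check this condition with the help of estimates
for numbers of multipartitions.
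\end{abstract}

\maketitle

\section{Introduction} \label{sec:intro}

The subject of this paper is an upper bound, conjectured by Malle and Robinson
\cite{MR}, for the number of simple modules in a block of a finite group.

Let $p$ be a prime and let $B$ be a $p$-block of a finite group $G$, with defect
group $D$. Denote by $l(B)$ the number of irreducible Brauer characters in $B$,
and by $\sr(D)$ the \emph{sectional rank} of $D$, that is, the largest rank of an
elementary abelian section of $D$.

\begin{conjA}[Malle--Robinson]
 Every $p$-block $B$ with defect group $D$ satisfies
 $$l(B)\le p^{\sr(D)}.\eqno{\rm(MR)}$$
\end{conjA}

Malle and Robinson deduced (MR) for $p$-solvable groups from the
$k(GV)$-theorem, and noted that for abelian $D$ it follows from Alperin's weight
conjecture. They also verified it for many blocks of quasi-simple and nearly
simple groups. Hollenbach \cite{Ho1,Ho2} then treated the quasi-isolated blocks
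of exceptional groups of Lie type, with few exceptions. For arbitrary finite
groups and non-abelian defect groups the conjecture has remained open, even for
principal blocks or for large primes. No reduction to quasi-simple groups was
available, and it is left undecided in \cite[\S3]{MR} whether (MR) can be derived
from the weight conjecture. We show the following:

\begin{thmA}
 Let $B$ be a $p$-block of a finite group, with defect group $D$. Suppose that
 \begin{enumerate}
  \item[\rm(1)] $p\ge5$, or
  \item[\rm(2)] $B$ is the principal block.
 \end{enumerate}
 Then $l(B)\le p^{\sr(D)}$.
\end{thmA}

The proof depends on the classification of finite simple groups. It also depends
on the numerical blockwise Alperin weight conjecture, which is proved in the
recent preprint \cite{OAI}; this enters only through Lemma~\ref{lem:weights}.

We do not settle the conjecture for non-principal blocks at the primes $2$
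and~$3$. Our reduction (Theorem~\ref{thm:red}) is valid at these primes as well,
but there we have checked its hypothesis only for principal blocks.

The bound leaves little room. Equality holds for the principal $3$-block of
$\tw2F_4(2)'$, and for each $p\ge5$ there are blocks with non-abelian defect
groups and $l(B)=p^{\sr(D)}-1$, see \cite{MR}. As explained in \cite[\S4]{MR},
Theorem~1 and Brauer's second main theorem also give $k(B)\le p^{\sr(D)}k(D)$
for the number $k(B)$ of ordinary irreducible characters, under either
hypothesis. Here $k(D)$ is the class number of $D$.

For groups of Lie type we adopt the strategy by which Malle \cite{Ma} studied two
other inequalities, concerning $k(B)$. One passes to unipotent blocks by the
theorems of Bonnaf\'e--Dat--Rouquier and Enguehard, and expresses their
invariants through numbers of multipartitions. Once the defect groups are
non-abelian, these numbers lie well below Olsson's bound \cite{Ol84}. Here we use
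this margin to absorb the outer automorphisms. Permutations of components cannot
be absorbed in this way, because of the extremal examples above, and for them we
count invariant classes in subgroups of wreath products. The use of invariant
classes of normal subgroups in such problems goes back to work on the
$k(GV)$-problem, see Keller \cite{Ke} and Guralnick--Mar\'oti \cite{GuM}. Related
results on full wreath products can be found in \cite{GG,HMM}.
\medskip

Section~\ref{sec:wr} contains the counting argument for wreath products, which is
applied to linear groups in Section~\ref{sec:lin}. The reduction to quasi-simple
groups is carried out in Section~\ref{sec:red}. The resulting condition is
checked for alternating and sporadic groups in Section~\ref{sec:alt}, for groups
of Lie type in characteristic~$p$ in Section~\ref{sec:def}, and for the other
groups of Lie type in Section~\ref{sec:cross}, where the proof of Theorem~1 is
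completed.

\section{Classes in wreath products} \label{sec:wr}

We fix the prime $p$. For a finite group $X$ let $k(X)$ be the number of its
conjugacy classes and $l(X)$ the number of $p$-regular ones. Let $a(X)$ be the
product of the numbers $l(S)$ over the composition factors $S$ of $X$. Thus
$a(X)\le|X|_{p'}$, with equality when $X$ is solvable. We write $k(d,w)$ for the
number of $d$-multipartitions of~$w$.

By \cite[Thm.~1.1 and Cor.~3.2]{GM}, a permutation group of degree $n\ge4$ has at
most $5^{(n-1)/3}$ classes, and a primitive one has at most $k(1,n)$. In
particular $2^{n-1}$ is an upper bound for every $n$.

\subsection{Invariant classes}
Let $X$ act on a finite non-empty set $\Om$. We put
$$l(X,\Om):=\sum_{\om\in\Om/X}l(X_\om).$$
This is the number of $X$-orbits of pairs $(y,\om)$ with $y\in X_\om$
$p$-regular. It does not change if we factor out a normal $p$-subgroup acting
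trivially on $\Om$. If $X$ is solvable, it does not decrease if we replace $X$ by
a Hall $p'$-subgroup.

Let $M\unlhd X$, and let $x,y\in X$ be such that $[x,y]\in M$ and $yM$ is
$p$-regular. Define $\nu_M(x,y;\Om)$ to be
$$\frac1{|M|}\,\big|\{(x',y',\om)\in Mx\times My\times\Om\mid
  y'\text{ $p$-regular},\ [x',y']=1,\ x',y'\in X_\om\}\big|.$$
By the orbit counting lemma, this is the number of $x$-stable $M$-orbits of pairs
$(y',\om)$ with $y'\in My\cap X_\om$ $p$-regular. We set
$l_x(M,\Om):=\nu_M(x,1;\Om)$, so that $l_x(M,\Om)\le l(M,\Om)$. When $\Om$ is a
point we omit it.

\begin{lem}   \label{lem:nu}
 In the above situation we have:
 \begin{enumerate}
  \item[\rm(a)] $\nu_M(x,y;\Om)\le\min\{l_x(M,\Om),l_y(M,\Om)\}$.
  \item[\rm(b)] Let $M\le N\unlhd X$, and let $\Om=\Om_1\times\Om_2$ be a product
   of $X$-sets with $M$ acting trivially on $\Om_2$. Then for all $t\in X$,
   $$l_t(N,\Om)\le l_{tM}(N/M,\Om_2)\cdot\max_{x\in Nt}l_x(M,\Om_1).$$
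 \end{enumerate}
\end{lem}

\begin{proof}
Only those $M$-orbits on $\Om$ which are stable under $x$ and $y$ contribute to
$\nu_M(x,y;\Om)$. For such an orbit we can choose $x,y$ within their cosets so as
to fix one of its points $\om$, and replace $M$ by $M_\om$. So in (a) we may
assume that $\Om$ is a point.

Then $\nu_M(x,y)$ is the trace of $x$ on the space of $M$-invariant functions on
the $p$-regular elements of $My$. As $M\langle y\rangle/M$ is a cyclic
$p'$-group, we obtain a basis of this space by choosing one extension to
$M\langle y\rangle$ of each $y$-invariant $\theta\in\IBr(M)$. On this basis $x$
acts monomially, with roots of unity as coefficients. So the trace is at most the
number of $\theta$ fixed by both $x$ and $y$, and (a) follows from Brauer's
permutation lemma.

For (b), sort the triples counted by $l_t(N,\Om)$ according to their images
$(xM,yM,\om_2)$. These images are among the triples counted by
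$l_{tM}(N/M,\Om_2)$, and each has $|M|\,\nu_M(x,y;\Om_1)$ preimages. Now apply~(a).
\end{proof}

As special cases we record
$$l(X,\Om)\le l(X/M)\,l(M,\Om)\qquad\text{and}\qquad
  l(X,\Om)\le l(X)|\Om|\le a(X)|\Om|.$$
From now on $X\wr\fS_n$ acts on $\Om^n$ by the product action.

\begin{lem}   \label{lem:cycle}
 Let $M\le X^n$ have projections $M_1,\ldots,M_n$. If $t\in X\wr\fS_n$ normalises
 $M$ and induces an $n$-cycle, then $l_t(M,\Om^n)\le a(M_1)|\Om|$.
\end{lem}

\begin{proof}
An element of $Mt$ has at most $|\Om|$ fixed points on $\Om^n$. So it suffices to
prove $l_t(M)\le a(M_1)$ whenever $M$ is subdirect in
$M_1\times\cdots\times M_n$ and is stable under an automorphism $t$ which permutes
the factors cyclically. We use induction on $|M_1|$.

Suppose that $1<Y_1<M_1$ is characteristic, and let $Y$ be the product of its
$t$-conjugates. The first projection of $M\cap Y$ is normal in $Y_1$, and that of
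$M/(M\cap Y)$ is $M_1/Y_1$. We conclude by Lemma~\ref{lem:nu}(b) and induction.

If $M_1$ is abelian, then $l_t(M)=|C_M(t)|_{p'}\le|M_1|_{p'}$. There remains the
case $M_1\cong S^j$ with $S$ non-abelian simple. Then $M$ is a direct product of
diagonal subgroups of $S^{jn}$. Since $t$ has at most $j$ orbits on the factors
of $S^{jn}$, it has at most $j$ orbits on those of $M$. Hence
$l_t(M)\le l(S)^j$.
\end{proof}

\subsection{Estimates for permutation groups}

\begin{lem}   \label{lem:a(P)}
 Every $P\le\fS_n$ satisfies $a(P)\le3^{n-1}$.
\end{lem}

\begin{proof}
Since $a$ is multiplicative along normal series, induction on $n$ reduces this to
primitive groups. If $n\le4$ or $P\not\ge\fA_n$, then $|P|\le3^{n-1}$ by
\cite[Cor.~1.4]{Mar}. Otherwise $a(P)\le2k(\fA_n)\le2^n\le3^{n-1}$.
\end{proof}

\begin{lem}   \label{lem:prim}
 Let $w_j$, $j\ge2$, be positive numbers with $w_j\le3^{1-j}$ for all $j$, and
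 $w_j\le3^{2-j}/4$ when $p\nmid j$. For a permutation $t$ let $w(t)$ be the
 product of the $w_j$ over the lengths $j$ of its non-trivial cycles. If
 $P\le\fS_n$ is primitive and $n\ge2$, then
 $$\frac1{|P|}\sum_{t\in P}w(t)+\sum_y w(y)\le1,$$
 where $y$ runs over representatives of the non-trivial $p$-regular classes of $P$.
\end{lem}

\begin{proof}
Let $\mu$ be the minimal degree of $P$. The first term is at most
$1/|P|+3^{-\mu/2}$. For $n\le3$ the claim is checked directly.

Let $n\ge4$ and $P\ge\fA_n$. We have $\prod_{j\ge2}(1-3^{2-j}/4)^{-1}<1.52$, so
for $\fS_n$ the second term is less than $0.52$. In $\fA_n$ there are at most two
classes of each cycle type and no transpositions, so there it is less than
$2(0.52-0.25)=0.54$. As $1/12+1/3+0.54<1$, we are done in this case.

Now let $P\not\ge\fA_n$. Then $\mu\ge4$, and $\mu\ge2(\sqrt n-1)$ by \cite{LS}.
The second term is at most $(k(P)-1)2^{-\mu}$. The list of primitive groups of
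small degree \cite{DM} shows that $k(P)\le5$ for $n=5$, $k(P)\le11$ for $n\le9$,
and $k(P)\le15$ for $n\le15$. Since $|P|\ge n$, and $\mu\ge5$ for $n\ge10$, this
settles all $n\le15$.

For $n\ge16$ we have $\mu\ge6$, so it suffices to show that
$$k(P)-1\le0.9\cdot2^\mu.$$
By \cite[Thm.~4 and Table~2]{BG} we are in one of the following cases:
\begin{enumerate}
 \item[(i)] $\mu\ge n/2$, or else $n>60$ and $\mu\ge n/3$;
 \item[(ii)] $P=\PSU_4(2).2$ or $\Sp_6(2)$, of degree $27$ or $28$, and $\mu=12$;
 \item[(iii)] $\fA_c^r\le P\le\fS_c\wr\fS_r$ and $n=\binom cj^r$, where $c\ge5$,
  $1\le j<c/2$ and $jr>1$.
\end{enumerate}
In (i) the bound $k(P)\le k(1,n)$ suffices: use $k(1,n)<\exp(\pi\sqrt{2n/3})$ for
$n\ge125$ and the values of $k(1,n)$ for smaller $n$. In (ii) we have $k(P)\le30$.
In (iii) we get $\mu\ge cr-2$ if $r\ge2$, while $c\ge7$ and
$\mu\ge\sqrt2(c-1)-2$ if $r=1$. Either way $k(P)\le5^{(cr-1)/3}\le2^{\mu-1}$.
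\end{proof}

\subsection{Bounded actions}
Put $\ga:=3$ if $p=2$ and $\ga:=4$ otherwise. Let $m>2$ be a power of $p$. We call
$(X,\Om)$ \emph{$m$-bounded} if
$$l(Y,\Om)\le m\ \text{ for all subnormal }Y\le X,\qquad\text{and}\qquad
  a(X)|\Om|\le m^2/\ga.$$
This property passes to subnormal subgroups. It certainly holds if $m\ge4$ and
$a(X)|\Om|\le m$.

\begin{prop}   \label{prop:wr}
 Boundedness is preserved by the following constructions.
 \begin{enumerate}
  \item[\rm(a)] If $(X_i,\Om_i)$ is $m_i$-bounded for $i=1,2$ and $G$ is subdirect
   in $X_1\times X_2$, then $(G,\Om_1\times\Om_2)$ is $m_1m_2$-bounded.
  \item[\rm(b)] Let $(X,\Om)$ be $m$-bounded and $G\le X\wr\fS_n$. Assume that the
   stabiliser in $G$ of each coordinate induces a subnormal subgroup of $X$ in that
   coordinate. Then $(G,\Om^n)$ is $m^n$-bounded.
 \end{enumerate}
\end{prop}

\begin{proof}
If $Y$ is subnormal in the group $G$ of (a), then $Y\cap X_1$ is subnormal in
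$X_1$ and $Y/(Y\cap X_1)$ is subnormal in $X_2$. So (a) follows from
Lemma~\ref{lem:nu}(b).

The hypothesis of (b) is inherited by subnormal subgroups, so we need only bound
$l(G,\Om^n)$ and $a(G)$. We use induction on $n$, the case $n=1$ being clear. Put
$N=G\cap X^n$ and $P=G/N$. If $P$ is intransitive, we apply (a). If $P$ is
transitive with a block of size $1<j<n$, let $X'\le X\wr\fS_j$ be the group
induced by the stabiliser of that block. Then $(X',\Om^j)$ is $m^j$-bounded, and
we apply the inductive hypothesis to the usual embedding of $G$ into
$X'\wr\fS_{n/j}$.

So let $P$ be primitive. The group $N$ has a normal series of length $n$ whose
factors are subnormal in $X$. By Lemma~\ref{lem:a(P)},
$$a(G)|\Om|^n\le3^{n-1}(m^2/\ga)^n\le m^{2n}/\ga.$$
Given $t\in G$, filter $N$ by the kernels of its projections onto the first $i$
cycles of $t$, and apply Lemma~\ref{lem:nu}(b) repeatedly. A cycle of length one
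contributes a factor of at most $m$. By Lemma~\ref{lem:cycle}, any other cycle
contributes at most $m^2/\ga$. Thus $l_t(N,\Om^n)\le m^nw(t)$ with
$w_j:=m^{2-j}/\ga$, and these numbers satisfy the hypothesis of
Lemma~\ref{lem:prim}. Finally,
$$l(G,\Om^n)=\frac1{|P|}\sum_{(xN,yN)}\nu_N(x,y;\Om^n),$$
where the sum is over commuting pairs in $P$ with $yN$ $p$-regular. By
Lemma~\ref{lem:nu}(a) we can bound a summand by $m^nw(x)$ if $y\in N$, and by
$m^nw(y)$ otherwise. Now Lemma~\ref{lem:prim} gives $l(G,\Om^n)\le m^n$.
\end{proof}

\section{Linear groups} \label{sec:lin}

The next result will control the action of a group on its largest normal
$p$-subgroup. Recall the $k(GV)$-theorem \cite{GMRS}: if $V$ is a finite
$\FF_p$-space and $H\le\GL(V)$ is a $p'$-group, then $k(V\rtimes H)\le|V|$.
Applied to a Hall $p'$-subgroup, it shows that $l(H)\le|V|$ for every solvable
$H\le\GL(V)$.

\begin{prop}   \label{prop:lin}
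 Let $V$ be a finite $\FF_p$-space with $|V|>2$, and let $H\le\GL(V)$. Then
 $l(H)\le|V|$ and $a(H)\le|V|^2/\ga$. Hence $H$, acting on a point, is
 $|V|$-bounded.
\end{prop}

\begin{proof}
We use induction on $|V|$, for all primes simultaneously. If $0<U<V$ is a
submodule, then $H$ acts on $U\oplus V/U$ with kernel a $p$-group, and
Proposition~\ref{prop:wr}(a) applies; summands of order~$2$ are ignored. If $V$ is
irreducible and imprimitive, the summands have order greater than~$2$ and
Proposition~\ref{prop:wr}(b) applies. So let $V$ be irreducible and primitive.
Then every normal subgroup acts homogeneously, and the abelian ones are cyclic.

Let $C$ be a maximal abelian normal subgroup. If $C_H(C)=C$, then $C$ spans a
field of some order $q=p^f\le|V|$, and $H/C$ embeds into its Galois group. So $H$
is solvable and $a(H)\le(q-1)f_{p'}\le|V|^2/\ga$.

Otherwise choose $R\unlhd H$ minimal subject to being non-abelian and
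centralising $C$. All its proper $H$-invariant subgroups lie in $C$, so $R/Z(R)$
is a chief factor of $H$. Hence $R$ is either a central product of $H$-conjugate
quasi-simple groups, or an $r$-group for some prime $r\ne p$, with $R/Z(R)$ a
symplectic space. The algebra spanned by $R$ is a matrix algebra over a field $K$
of order $q=p^f$. Put $n=\dim_KV$ and $H_0=C_H(K)$, so that $H/H_0$ is cyclic of
order dividing $f$.
\smallskip

\emph{Case 1: $R$ is reducible or has several components.} Then $H$ preserves a
decomposition $V=U_1\otimes_K\cdots\otimes_KU_t$ with $t\ge2$ and
$d_i=\dim U_i\ge2$. Either $t=2$ and both factors are preserved, or all $d_i$ are
equal and each $U_i$ is a module for a quasi-simple group. Let $H_1\le H_0$ be the
subgroup preserving all factors. Its preimage $\hat H_1$ in $\prod\GL(U_i)$ is a
central extension of $H_1$ by $Z_0\cong(K^\times)^{t-1}$. With
$\sigma=\sum d_i\le n$, induction gives $l(\hat H_1)\le q^\sigma$ and
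$a(\hat H_1)\le q^{2\sigma}/\ga^t$. Therefore
$$a(H)\le\frac{f\,3^{t-1}q^{2\sigma}}{(q-1)^{t-1}\ga^t}\le\frac{q^{2n}}\ga
  \qquad\text{and}\qquad l(H)\le f\kappa\,q^\sigma,$$
where $\kappa=l(H_0/H_1)\le2^{t-1}$. The last bound is at most $q^n$ unless $n=4$.
(For $t=3$ and $d_i=2$ note that $\kappa\le3<q$.)

If $n=4$, determinants show that $Z_0$ acts on the $p$-regular classes of
$\hat H_1$ with stabilisers of order at most $\gcd(2,q-1)$. So
$l(H)\le f\kappa\gcd(2,q-1)q^4/(q-1)$. This is at most $q^4$, because $\kappa\le2$,
and $\kappa=1$ if $q$ is even or $q=3$.
\smallskip

In the remaining cases $R$ is absolutely irreducible over $K$, and $Z:=C_H(R)$ is
contained in $K^\times$.
\smallskip

\emph{Case 2: $R$ is an $r$-group.} Then $r\mid q-1$, $n=r^e$ and $|RZ:Z|=n^2$. The
group $Y=H_0/RZ$ embeds into $\Sp_{2e}(r)$, and into $\GO_{2e}^\pm(2)$ if $q=3$.
The orders of these groups give
$$a(H)\le f(q-1)n^2|Y|_{p'}\le q^{2n}/4.$$
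To bound $l(H)$ we may assume that $Y$ is not solvable, so $n\ge4$. By induction
for the prime $r$, the group $Y$ has at most $n^2$ classes of $r$-regular
elements $y$. Summing over them,
$$k(Y)\le\sum_y|C_Y(y)|_r\le n^2r^{e^2}.\eqno{(*)}$$
Now $l(H)\le f(q-1)n^2l(Y)$, and by $(*)$ this is at most $q^n$ except in the
following situations.
\begin{itemize}
 \item $n=4$. Here $Y$ is one of $\fA_5,\fS_5,\fA_6,\fS_6$. It has at most two
  orbits on the non-trivial characters of $RZ/Z$, and the stabilisers lie in
  $\fS_6$. So $k(H_0/Z)\le11+2\cdot14=39$, and $39f(q-1)\le q^4$.
 \item $n=8$ and $q\in\{5,7\}$. The centraliser in $\Sp_6(2)$ of a non-trivial
  element of odd order has $2$-part at most $2^4$. So $(*)$ gives
  $k(Y)\le2^9+63\cdot2^4=1520$, and $(q-1)\cdot64\cdot1520<q^8$.
 \item $n=16$ and $q=3$. In the same way $k(Y)\le2^{13}+255\cdot2^7$, which suffices.
 \item $n=8$ and $q=3$. If $Y\le\GO_6^+(2)\cong\fS_8$, then $k(Y)\le42$. If
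  $Y\le\GO_6^-(2)$, its Sylow $2$-subgroups still embed into $\fS_8$. So it has at
  most $42$ classes of $2$-elements. The other $3$-regular elements have order $5$
  or $10$ and form at most $8$ classes. Thus $l(H)\le2\cdot64\cdot50<3^8$.
 \item $n=9$ and $q=4$. Here $|H|_{2'}\le3\cdot81\cdot405<4^9$.
\end{itemize}
\smallskip

\emph{Case 3: $R$ is quasi-simple.} Put $S=R/Z(R)$. Since $H/Z\le\Aut(S)$, we get
$a(H)\le|V|$, and hence both assertions, as soon as
$$l(S)\,|\Out(S)|_{p'}\le q^n/(q-1).\eqno{(**)}$$
The right hand side is at least $p^n/(p-1)\ge2^n$.

First let $S$ not be of Lie type in characteristic~$p$. Compare the lower bounds
for $n$ in \cite[\S5.3]{KL} with the class numbers, using \cite{Atlas} for small
groups and \cite{FG,GM} for the others. This gives $k(S)|\Out(S)|\le2^n$ except
for the groups in Table~\ref{tab:small}. For these $(**)$ is read off from the
table. The smaller values $n=2$ for $\fA_5$ and $n=3$ for $\fA_7$ occur only with
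$q\ge9$, and then $(**)$ holds as well.

\begin{table}[htb]
\caption{Simple groups with small representations}   \label{tab:small}
{\small$\begin{array}{r|cccccccc}
 S& \fA_5& \PSL_2(7)& \fA_6& \fA_7& \PSL_3(4)& \PSU_4(2)& \PSU_4(3)& \Om_8^+(2)\\
\hline
 k(S)& 5& 6& 7& 9& 10& 20& 20& 53\\
 |\Out(S)|& 2& 2& 4& 2& 12& 2& 8& 6\\
 n\ge& 3& 3& 3& 4& 4& 4& 6& 8
\end{array}$}
\end{table}

Now let $S$ be of Lie type in characteristic~$p$, coming from an algebraic group of
rank $\rho$, with field parameter $q_0=p^{f_0}$. (For Suzuki and Ree groups,
$q_0^2$ is the size of the field.) Then $l(S)\le q_0^\rho$ and
$|\Out(S)|_{p'}\le q_0^2$. Recall that $K$ is the field of definition of $V$.
Steinberg's tensor product theorem and the minimal dimensions in
\cite[\S5.4]{KL} show that $q^{n-1}\ge q_0^{\rho+2}$, which gives $(**)$, with
three exceptions.

The first is $S=\PSp_4(q)$ with $n=4$, where $|\Out(S)|_{p'}\le q$. The second is
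$S=\PSL_2(q_0)$ with $n>2$. Here either $q^{n-1}\ge q_0^2$, or $q_0=q^2$ and $n=4$,
and the left hand side of $(**)$ is at most $(q_0+1)(f_0)_{p'}$. So $(**)$ holds in
both cases.

The third exception is $R=\SL_n(q)$. Then
$a(H)\le f(q-1)\gcd(n,q-1)\,l(S)\le q^{2n}/4$. The $p$-regular classes of $H_0$ are
determined by characteristic polynomials. So, as a set acted on by the cyclic
group $E=H/H_0$, the set $\IBr(H_0)$ embeds into $K^n$ with the Galois action. By
Clifford theory and the $k(GV)$-theorem,
$$l(H)\le l(E,K^n)\le l(E_{p'},K^n)=k(K^n\rtimes E_{p'})\le q^n.$$
This completes the induction.
\end{proof}

\section{Reduction to quasi-simple groups} \label{sec:red}

Let $\bk$ be an algebraically closed field of characteristic~$p$. We identify
blocks with their idempotents. For a block $B$ with maximal Brauer pair $(D,e_D)$
we write $\cF_B$ for its fusion system, and $(Q,e_Q)$ for the Brauer pair below
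$(D,e_D)$ belonging to $Q\le D$. We refer to \cite{AKO} for fusion systems. We
will repeatedly use that a subgroup is normal in a saturated fusion system if and
only if it has a central series of strongly closed subgroups
\cite[Prop.~I.4.6]{AKO}.

\subsection{Normal subgroups of fusion systems}

\begin{lem}   \label{lem:weights}
 Let $B$ be a block of $G$ and $R=O_p(\cF_B)$. Then the block $e_R$ of
 $N_G(R,e_R)$ has the same defect group and the same number of simple modules
 as $B$.
\end{lem}

\begin{proof}
This block has defect group $D$, fusion system $N_{\cF_B}(R)=\cF_B$, and the same
Brauer pairs $(Q,e_Q)$ for $R\le Q\le D$. By \cite{OAI}, the number of simple
modules in any block of a finite group equals the number of conjugacy classes of
its weights. For $B$ the latter number is a sum over the classes of
$\cF_B$-centric radical subgroups $Q$, each summand counting the characters of
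defect zero of $N_G(Q,e_Q)/Q$ lying over $e_Q$ (see \cite[\S IV.5]{AKO}). Every
such $Q$ contains $R$ by \cite[Prop.~I.4.5]{AKO}, and then
$N_G(Q,e_Q)\le N_G(R,e_R)$. So the sums for the two blocks agree.
\end{proof}

\begin{lem}   \label{lem:Op}
 Let $N\unlhd G$ and let the block $B$ of $G$ cover the block $b$ of $N$. For
 suitable maximal Brauer pairs, with defect groups $D$ and $T=D\cap N$, we have:
 \begin{enumerate}
  \item[\rm(a)] $O_p(\cF_b)\le O_p(\cF_B)$.
  \item[\rm(b)] If $G/N$ is an abelian $p'$-group, then
   $O^{p'}(\Aut_{\cF_b}(Q))=O^{p'}(\Aut_{\cF_B}(Q))$ for all $Q\le T$.
  \item[\rm(c)] If $G/N$ is abelian, then $O_p(\cF_b)=O_p(\cF_B)\cap N$.
 \end{enumerate}
\end{lem}

\begin{proof}
By the Fong--Reynolds theorem we may assume that $b$ is $G$-stable. Kessar and
Stancu \cite[\S3]{KS} construct a saturated fusion system $\cF^+$ which contains
$\cF_B$, and which contains $\cF_b$ as a weakly normal subsystem. Its morphisms
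between subgroups of $T$ are those induced by $G$ on $b$-Brauer pairs. Each of
them is the composite of an automorphism of $\cF_b$ and a morphism in $\cF_b$. So
the terms of the upper central series of $O_p(\cF_b)$ are strongly closed in
$\cF^+$, and hence in $\cF_B$. This gives (a).

In the situation of (b), the $p'$-group $\Hom(G/N,\bk^\times)$ is transitive on
the blocks of $C_G(Q)$ covering the block $e_Q$ of $C_N(Q)$. Its action commutes
with that of $N_G(Q,e_Q)$, which therefore acts on these blocks through a
$p'$-group. Thus $\Aut_{\cF_B}(Q)$, like $\Aut_{\cF_b}(Q)$, is normal of $p'$-index
in $\Aut_{\cF^+}(Q)$. This proves (b).

It also shows that $\cF_b$ and $\cF_B$ both contain the weakly normal subsystem
$O^{p'}(\cF^+)$ of $\cF^+$, see \cite[Thm.~I.7.7]{AKO}. By the argument for (a), all
four systems have the same largest normal subgroup. So (c) holds for
$p'$-quotients. If $G/N$ is a $p$-group, then $\cF_b\subseteq\cF_B$, and (c)
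follows from (a) and the criterion on central series. The general case of (c) is a
combination of these two.
\end{proof}

\subsection{The reduction theorem}
Let $b$ be a block of a quasi-simple group $L$, with defect group $T$, and put
$\bar T=T/O_p(L)$. We call $(L,b)$ \emph{relevant} if $\bar T\ne1$ and
$O_p(\cF_b)=O_p(L)$. Then $\bar T$ is non-abelian, since otherwise $T$ would be
normal in $\cF_b$. In particular $\sr(\bar T)\ge2$.

We say that an element of the stabiliser $\Out(L)_b$ is \emph{inner on $b$} if its
representatives induce inner automorphisms of the algebra $\bk Lb$. Such an
element acts trivially on $\IBr(b)$ and on $O_p(L)$. A relevant pair $(L,b)$ is
called \emph{bounded} if the following holds:
\begin{quote}
 Every $X\le\Out(L)_b$ has a normal $p'$-subgroup $I$, consisting of elements
 inner on $b$, such that $(X/I,\IBr(b))$ is $p^{\sr(\bar T)}$-bounded.
\end{quote}

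\begin{thm}   \label{thm:red}
 Let $p$ be any prime. If all relevant pairs are bounded, then {\rm(MR)} holds for
 all $p$-blocks of finite groups. If all relevant pairs $(L,b)$ with $b$ principal
 and $O_{p'}(L)=1$ are bounded, then {\rm(MR)} holds for all principal $p$-blocks.
\end{thm}

\begin{proof}
Let $(G,B)$ be a counterexample with $|G:Z|$ minimal, where $Z=O_{p'}(Z(G))$. By
the Fong--Reynolds theorem, every block of a normal subgroup covered by $B$ is
$G$-stable. Suppose that $B$ covers a nilpotent block of some $M\unlhd G$
containing $Z$. By \cite{KP}, $B$ is then Morita equivalent to a block, with
isomorphic defect groups, of a central $p'$-extension of a group of order
$|G:M|\,|D\cap M|$. So $M=Z\times(D\cap M)$ by minimality. It follows that
$O_{p'}(G)=Z$, and that no block of a component lying below $B$ has central defect
group. In the principal block case we reach the same conclusions by factoring out
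$O_{p'}(G)$.

By Lemma~\ref{lem:weights} and minimality, $O_p(\cF_B)$ equals $U:=O_p(G)$. (If $B$
is principal, then so is $e_R$.) Let $L_1,\ldots,L_t$ be the components of $G$ and
$E$ their product. Let $b_i$ be the block of $L_i$ below $B$, with defect group
$T_i=D\cap L_i$. Lemma~\ref{lem:Op}(a), applied to $L_i\unlhd E\unlhd G$, shows
that each $(L_i,b_i)$ is relevant. Put
$$N=F^*(G)=ZUE,\qquad V=U/\Phi(U)(U\cap E),\qquad\Om=\prod_i\IBr(b_i).$$
If $b$ is the block of $N$ below $B$, then $\IBr(b)\cong\Om$ as $G$-sets. The group
$V\times\prod\bar T_i$ is a quotient of $D\cap N$, whence
$$m:=|V|\prod_ip^{\sr(\bar T_i)}\le p^{\sr(D)}.$$

Choose one component $L_i$ in each $G$-orbit, and let $n_i$ be the length of that
orbit. Let $X_i\le\Out(L_i)_{b_i}$ be the group induced by $N_G(L_i)$, and choose
$I_i\unlhd X_i$ as in the definition of boundedness. We obtain homomorphisms
$G\to(X_i/I_i)\wr\fS_{n_i}$ compatible with the action on $\Om$, and a homomorphism
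$G\to\GL(V)$. Let $K\ge N$ be the intersection of all their kernels. By
Propositions~\ref{prop:wr} and~\ref{prop:lin} (the factor $\GL(V)$ is trivial if
$|V|\le2$) we have
$$l(G/K,\Om)\le m.$$

Let $x\in K$ be a $p'$-element. It is inner on each $b_i$, so it centralises
$U\cap E=\prod O_p(L_i)$. As it centralises $V$, it centralises $U$ by coprime
action. The algebra $\bk Nb$ is generated by the commuting images of $\bk[ZU]$ and
the $\bk L_ib_i$. Hence $x$ induces an inner automorphism of $\bk Nb$.

If moreover $x$ centralises $E$, then $x\in C_G(N)\le N$, and so $x\in Z$. Thus
$C_K(E)/Z$ is a $p$-group. So $C_K(E)$ is nilpotent and lies in $N$. Since
$K/EC_K(E)$ embeds into a product of copies of the $I_i$, it follows that $K/N$ is
a $p'$-group. Therefore all of $K$ acts on $\bk Nb$ by inner automorphisms.

In this situation each block algebra of $K$ covering $b$ is the tensor product of
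$\bk Nb$ with a matrix algebra \cite{Ku}. So for the block $B_K$ of $K$ below $B$,
restriction defines a bijection $\IBr(B_K)\to\IBr(b)$. It is $G$-equivariant, as
$B_K$ is $G$-stable. By Clifford theory at most $l(G_\psi/K)$ irreducible Brauer
characters of $G$ lie over a given $\psi\in\IBr(B_K)$. Hence
$l(B)\le l(G/K,\Om)\le m\le p^{\sr(D)}$, a contradiction.
\end{proof}

\subsection{Inner automorphisms of blocks}
Let $L\unlhd\Gamma$ and let $b$ be a $\Gamma$-stable block of $L$ with defect group
$T$. The elements of $\Gamma$ which induce inner automorphisms of $\bk Lb$ form a
normal subgroup $\Gamma[b]\ge LC_\Gamma(L)$. We have $x\in\Gamma[b]$ if and only if
$\bk Lbx$ contains a non-nilpotent element centralising $L$. Indeed, some power of
such an element lies in the local ring $Z(\bk Lb)$, so it is a unit. This has two
well-known consequences.
\begin{enumerate}
 \item[(I1)] If $x\in\Gamma[b]$, then $Lx$ meets $C_\Gamma(T)$. (Apply the Brauer
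  homomorphism $\Br_T$ to the unit.)
 \item[(I2)] If $b$ is principal and $x$ centralises $T$, then $x\in\Gamma[b]$.
  (The sum of the $L$-conjugates of $x$ has non-zero augmentation.)
\end{enumerate}
For other blocks we use the following variant of the pairing of Dade \cite{Da} and
Murai \cite{Mu}.

\begin{lem}   \label{lem:inner}
 Let $A=C_T(A)$ be a characteristic subgroup of $T$. Let $W\unlhd\hat W$ be the
 groups of automorphisms of $A$ induced by $N_L(A,e_A)$ and by $N_\Gamma(A,e_A)$.
 Then there is $W_0\unlhd\hat W$ with $O^{p'}(W)\le W_0\le W$ such that
 $$|\Gamma:\Gamma[b]|_{p'}\le|\hat W:W_0|_{p'}.$$
 Moreover, $O:=\Gamma/LC_\Gamma(L)$ has a normal subgroup $O_0$ such that
 $\hat W/W\cong O/O_0$ and $W/W_0$ is isomorphic to an abelian quotient of $O_0$.
\end{lem}

\begin{proof}
Put $H=N_L(A,e_A)$, $\hat H=N_\Gamma(A,e_A)$, $C=C_L(A)$ and $\hat C=C_{\hat H}(A)$.
By the Frattini argument $\Gamma=L\hat H$, so $\Gamma/L\hat C\cong\hat W/W$. Let
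$O_0$ be the image of $\hat C$ in $O$.

The block $e_A$ of $C$ has central defect group $A$, so $\bk Ce_A$ is a matrix
algebra over $\bk A$. Every $x\in\hat C$ therefore acts on it as an inner
automorphism. Choose a unit $u\in\bk Ce_Ax$ centralising $C$. For $h\in H$ we have
$[x,h]\in C$, so $u^h=uz_h$ with $z_h\in(\bk A)^\times$. Let $\om_x(h)\in\bk^\times$
be the augmentation of $z_h$. Then $x\mapsto\om_x$ is a homomorphism
$\hat C\to\Hom(W,\bk^\times)$, which is trivial on $CC_\Gamma(L)$. Let $W_0$ be the
intersection of the kernels of the $\om_x$, so that $W/W_0$ is dual to the image of
this homomorphism. It remains to show that every $p'$-element $x\in\hat C$ with
$\om_x=1$ lies in $\Gamma[b]$.

For such $x$ all $z_h$ are unipotent, so $v=u^{p^j}$ centralises $H$ for large $j$.
Put $v'=b\Tr_H^L(v)\in\bk Lbx^{p^j}$. As a block of $H$, $e_A$ has defect group
$T$. So $v=ve_A$ is a relative trace from $T$, and
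$$\Br_T(\Tr_H^L(v))=\Tr_{N_H(T)}^{N_L(T)}(\Br_T(v)).$$
An element of $N_L(T)\setminus H$ normalises $A$ and sends $e_A$ to an orthogonal
idempotent. Hence $e_T\Br_T(v')=e_T\Br_T(v)$. Here $e_T$ commutes with both Brauer
images, and the right hand side is not nilpotent as $v$ is a unit. So $v'$ is not
nilpotent. Thus $x^{p^j}\in\Gamma[b]$, and then also $x\in\Gamma[b]$.
\end{proof}

\section{Alternating and sporadic groups} \label{sec:alt}

For the rest of the paper $(L,b)$ is a relevant pair such that either $p\ge5$, or
$b$ is principal and $O_{p'}(L)=1$. We write $S=L/Z(L)$, $\Om=\IBr(b)$ and
$m=p^{\sr(\bar T)}$. Let $\bar b$ be the block of $\bar L=L/O_p(L)$ dominated by
$b$. It has defect group $\bar T$ and the same simple modules as $b$.

\begin{prop}   \label{prop:alt}
 If $S$ is alternating, sporadic or $\tw2F_4(2)'$, then $(L,b)$ is bounded.
\end{prop}

\begin{proof}
By \cite[Props.~5.2 and~5.3]{MR}, (MR) holds for the covering groups of $S$ and of
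$\fS_n$, and for the extensions of sporadic covering groups and of $\tw2F_4(2)'$
by outer automorphisms. In particular $|\Om|\le m$. Let $X\le\Out(L)_b$. If $p=2$,
then $a(X)=1$ and we are done. If $p$ is odd, then $S\ne\fA_6$ since $\bar T$ is
non-abelian, so $|X|\le2$. If $X$ is inner on $b$ we take $I=X$.

Suppose that $X$ is not inner on $b$. Then it is not inner on $\bar b$ either.
Indeed, if $O_p(L)\ne1$, then $p=3$, $b$ is principal and $O_3(L)\le[T,T]$. So a
$3'$-automorphism centralising $\bar T$ centralises $T$, and we can use (I1)
and~(I2).

It follows that a unique block $\tilde b$ of the corresponding extension $\bar L.2$
covers $\bar b$; for the difference of two such blocks would be a central unit
supported on the outer coset. Thus $l(X,\Om)=l(\tilde b)\le m$. Finally
$a(X)|\Om|\le2m\le m^2/4$, since $m\ge9$.
\end{proof}

\section{Groups of Lie type in characteristic $p$} \label{sec:def}

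Let $\bG$ be a simple, simply connected algebraic group with a Steinberg map $F$
such that $S=\bG^F/Z(\bG^F)$. Let $q$ be the corresponding field parameter.

\begin{prop}   \label{prop:def}
 If $\bG$ has characteristic $p$, then $(L,b)$ is bounded.
\end{prop}

\begin{proof}
We take $I=1$ throughout. Write $q=p^f$ and let $\rho$ be the rank of $\bG$. The
group $\bar L$ is a quotient of $\bG^F$, and $\bar T$ is a Sylow $p$-subgroup. The
set $\Om$ is parametrised by those $q$-restricted weights, other than the
Steinberg weight, which afford a given central character. So $|\Om|<q^\rho$. In
relative rank one the Sylow $p$-subgroups intersect trivially, so that $T$ is
normal in $\cF_b$. These groups are therefore not relevant.

Suppose that $S$ is not of type $A_2$, $A_3$, $\tw2A_3$ or $B_2$. Then the unipotent
radical of a suitable maximal parabolic subgroup has an elementary abelian quotient
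of order at least $q^{\rho+2}$. As $|\Out(S)|_{p'}\le q^2$, we get
$a(X)|\Om|\le m$.

In type $B_2$ we have $m\ge q^3$ and $|\Out(S)|_{p'}\le q$. In types $A_3$ and
$\tw2A_3$ we have $m\ge q^4$. With $d=|Z(\bG^F)|$, the central character determines
the first coordinate of a weight modulo $d$ in terms of the other two. So
$|\Om|\le\lceil q/d\rceil q^2$, while $\lceil q/d\rceil\,d\,(2f)_{p'}\le q^2$. Again
$a(X)|\Om|\le m$ in these cases.

Finally let $S=\PSL_3(q)$ and $d=\gcd(3,q-1)$. Here $m\ge q^2$ and
$|\Om|=(q^2-1)/d$, so $a(X)|\Om|\le(2f)_{p'}(q^2-1)\le q^4/\ga$. Let $Y\le X$. Its
subgroup $Y_0$ of diagonal automorphisms acts trivially on $\Om$. Let $C$ be the
$p'$-part of $Y/Y_0\le C_f\times C_2$, and put $c=|C|$. By Clifford theory
$l(Y,\Om)\le l(C,\Om')$, where $\Om'=\Om\times\Irr(Y_0)$ has fewer than $q^2$
elements.

The group $C_f\times C_2$ permutes the $2f$ base $p$ digits of a restricted weight
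regularly. So each non-trivial element of $C$ fixes at most $q-1$ points of $\Om$,
and
$$l(C,\Om')\le\big(q^2+(c^2-1)\,d\,(q-1)\big)/c.$$
This is at most $q^2$ if $c=1$ or $(c+1)d\le q+1$, which covers all $q\ne7$. For
$q=7$ a non-trivial element of $C$ inverts $Y_0$. So the factor $d$ can be omitted
from the estimate, and the claim follows.
\end{proof}

\section{Groups of Lie type in non-defining characteristic} \label{sec:cross}

Now let $S=\bG^F/Z(\bG^F)$ be of Lie type in characteristic different from $p$, and
not one of the groups treated so far. Exceptional covering groups do not arise:
their Sylow $p$-subgroups are abelian for $p\ge5$, and the exceptional part of the
multiplier is a $p'$-group. So $L$ is a quotient of $\bG^F$. The block of $\bG^F$
dominating $b$ is again relevant, and its boundedness implies that of $b$. We
therefore assume that $L=\bG^F$, now allowing $O_{p'}(L)\ne1$.

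Choose a regular embedding $\bG\hookrightarrow\tilde\bG$ and put
$\tilde L=\tilde\bG^F$. For $L=\SL_n(\eps q)$ with $\eps=\pm1$ we take
$\tilde L=\GL_n(\eps q)$, where negative parameters denote unitary groups. Let
$L_1/L$ be the $p'$-part of $\tilde L/L$. Let $b_1$ be a block of $L_1$ covering $b$,
and $\tilde b$ the block of $\tilde L$ covering $b_1$.

Until Section~\ref{sec:small} we assume that $p\ge5$. As $T$ is non-abelian, $p$
divides the order of the Weyl group. So $\bG$ is of classical type other than
$D_4$ and $B_2$, or of type $E_n$.

\subsection{A numerical criterion}
Let $J\unlhd\Out(L)_b$ be the group of elements inner on $b$, and put
$$\eta:=|\Out(L)_b:J|_{p'}.$$
We will estimate $\eta$ by applying Lemma~\ref{lem:inner} to
$\Gamma=L\rtimes\Aut(L)_b$.

\begin{lem}   \label{lem:crit}
 If $\la\eta\le m$ for some $\la\ge\max\{4,l(b_1)\}$, then $(L,b)$ is bounded.
\end{lem}

\begin{proof}
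First, $J$ has a normal $p$-complement. If $p\nmid|Z(L)|$, this is true of $\Out(L)$
itself. Otherwise $L$ is of type $A$, and $\Out(L)$ acts by the same power maps on
$Z(L)$ and on the cyclic group of diagonal automorphisms. So $J$ centralises the
$p$-part of the latter, and the assertion follows since the quotient by the
diagonal automorphisms is abelian.

For $X\le\Out(L)_b$ we take $I=O_{p'}(X\cap J)$. Then $(X\cap J)/I$ is a normal
$p$-subgroup of $X/I$ acting trivially on $\Om$. So it suffices to bound
$l(Y,\Om)$ and $a(Y)|\Om|$ for the subgroups $Y$ of $\Out(L)_b/J$.

The stabiliser of $b$ in $L_1$ maps onto an abelian normal $p'$-subgroup $\Delta$ of
$\Out(L)_b/J$. Each element of $\Om$ lies below an element of $\IBr(b_1)$, so
$\Delta$ has at most $\la$ orbits on $\Om$. Put $Y_0=Y\cap\Delta$. The
$\Delta$-orbit of $\om$ contributes
$|\Delta:Y_0\Delta_\om|\,|Y_0\cap\Delta_\om|\le|\Delta|$ to $l(Y_0,\Om)$. Hence
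$$l(Y,\Om)\le|Y:Y_0|_{p'}\,|\Delta|\,\la\le\eta\la\le m.$$
Also $a(Y)|\Om|\le\eta\,|\Delta|\,\la\le\eta^2\la\le m^2/4$.
\end{proof}

\subsection{An estimate for multipartitions}
As in \cite[\S5.2]{Ma}, we need to improve on the bound $k(d,w)\le d^w$ for
weights $w\ge p$.

\begin{lem}   \label{lem:multi}
 For $w\ge p\ge5$ we have $3(p-1)\,k(p-1,w)\le p^w$.
\end{lem}

\begin{proof}
For $d\ge3$ we have $k(d,w)\le d^w$ and $k(d,w_1+w_2)\le k(d,w_1)k(d,w_2)$, see
\cite[Lemma~5.4]{Ma}. So we may assume that $w=p$. For $p=5$ we have $k(4,5)=252$
and $12\cdot252<5^5$. For $p=7$ we have $k(6,7)\le k(6,5)k(6,2)=918\cdot27$, and
$18\cdot918\cdot27<7^7$. For $p\ge11$,
$$k(p-1,3)=(p-1)p(p+7)/6\le p^3/4.$$
Hence $k(p-1,p)\le4^{-\lfloor p/3\rfloor}p^p$, and $4^{\lfloor p/3\rfloor}\ge3(p-1)$.
\end{proof}

For an abelian $p$-group $A$ let $A[p]$ be the subgroup of elements of order
dividing~$p$. The kernel of $\Aut(A)\to\GL(A[p])$ is a $p$-group.

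\subsection{Special linear and unitary groups}

\begin{prop}   \label{prop:SL}
 If $p\ge5$ divides $|Z(L)|$, then $(L,b)$ is bounded.
\end{prop}

\begin{proof}
Here $L=\SL_n(\eps q)$ with $p\mid q-\eps$. The block $\tilde b$ is labelled by a
semisimple $p'$-element of $\tilde L$ whose centraliser has the form
$$M=\prod_{i=1}^r\GL_{w_i}\big((\eps q)^{\delta_i}\big),\qquad
  w_1\ge\cdots\ge w_r.$$
A Sylow $p$-subgroup of $M$ is a defect group of $\tilde b$, and $\cF_{\tilde b}$ is
the fusion system of $M$, see \cite{Br}. Put $w=\sum w_i$. As $T$ is non-abelian,
$w_1\ge p$.

The group $O_p(\cF_{\tilde b})$ contains $O_p(Z(M))$ and the Sylow $p$-subgroups of
the factors with $w_i<p$. By Lemma~\ref{lem:Op}(c) it meets $L$ in the cyclic group
$O_p(L)$, so it has rank at most~$2$. Thus $r\le2$, and if $r=2$ then $w_2=1$ or
$w_2\ge p$.

Let $\tilde A$ be the $p$-part of the diagonal torus of $M$, and put
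$A=\tilde A\cap L$. Then $A[p]$ has codimension at most one in
$\tilde A[p]\cong\FF_p^w$, so $m\ge p^{w-2}$. An element of $T\setminus A$ has a
Jordan block of size at least $p-1$ on $A[p]$, so it lies in no abelian normal
subgroup of $T$. Hence $A$ is characteristic and self-centralising. In the notation
of Lemma~\ref{lem:inner}, $O^{p'}(W)$ is the product of the groups $\fA_{w_i}$ with
$w_i\ge p$. Indeed, this holds for $\tilde b$, hence for $b_1$ as $\tilde L/L_1$ is a
$p$-group, and hence for $b$ by Lemma~\ref{lem:Op}(b).

The characters of $A[p]$ on the natural module are the $w$ coordinate functions,
and they are distinct. An automorphism of $L$ raises all eigenvalues of all
elements to one fixed power. So $\hat W$ acts on $A[p]$ through a subgroup of
$\FF_p^\times\times\fS_w$ normalising $O^{p'}(W)$. By Lemma~\ref{lem:inner},
$$\eta\le\begin{cases}2(p-1)& \text{if $r=1$ or $w_2=1$},\\
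                      8(p-1)& \text{otherwise}.\end{cases}$$

By \cite{BR}, $\tilde b$ is Morita equivalent to the principal block of $M$. The
bimodule is induced from one for $L$, so it is graded by $\tilde L/L_1$. Hence $b_1$
is Morita equivalent to the principal block of $M_1=M\cap L_1$. The index
$|M:M_1Z(M)|$ divides each $(w_i)_p$, so
$$l(b_1)\le\la:=\min_i\,(w_i)_p\cdot\prod_ik(1,w_i).$$
Using $k(1,w_i)\le2^{w_i-1}$, we find that $\la\eta$ is at most $(p-1)w_p2^w$ if
$r=1$, at most $(p-1)2^{w-1}$ if $w_2=1$, and at most $(p-1)w2^w$ if $w_2\ge p$. In
each case this is at most $p^{w-2}$, except when $r=1$ and $w=p=5$.

In that case $l(b_1)\le k(1,5)+4=11$ by \cite[Thm.~5.11]{Ma}, and $11\cdot8<5^3$. So
Lemma~\ref{lem:crit} applies throughout.
\end{proof}

\subsection{The generic case}
We use the following form of Enguehard's Jordan decomposition of blocks
\cite{En08}. Let $\bK$ be connected reductive with connected centre, and let $p\ge5$
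be good for $\bK$. Then a block of $\bK^F$ in the series of a semisimple
$p'$-element $s$ has the same fusion system and the same number of simple modules as
a unipotent block of $\bH^F$, where $\bH$ is dual to $C_{\bK^*}(s)$.

\begin{prop}   \label{prop:generic}
 Let $p\ge5$ be prime to $|Z(L)|$. If $L=E_8(q)$ and $p=5$, assume that $b$ is not
 isolated. Then $(L,b)$ is bounded.
\end{prop}

\begin{proof}
We have $\tilde L=L_1\times\tilde Z$ with $\tilde Z=O_p(Z(\tilde L))$. By
Lemma~\ref{lem:Op}(c), $O_p(\cF_{b_1})=1$, so $O_p(\cF_{\tilde b})=\tilde Z$. If $p$
is good, we apply Enguehard's theorem to $\tilde b$. Otherwise we take
$\tilde L=L=E_8(q)$. By \cite{BDR}, $b$ is then Morita equivalent to a block of a
proper Levi subgroup with the same fusion system, and we apply the theorem to that
block. In both cases we obtain a unipotent block $c$ of a group $\bH^F$ with
$\cF_c\cong\cF_{\tilde b}$ and $l(c)=l(b_1)$.
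\smallskip

\emph{Step 1: Decomposing the defect group.} Let the $H_i$ be the groups of fixed
points of the simply connected covers of the rational components of $[\bH,\bH]$. The
group to which we applied Enguehard's theorem has simply connected derived subgroup,
and $p$ is good for it. So the kernel of $\prod H_i\to\bH^F$ is a $p'$-group. The
block $c$ lies over unipotent blocks $c_i$ of the $H_i$, with defect groups $D_i$,
say.

Suppose that $p$ divides $|Z(H_i)|$. Then $H_i$ is of type $A$, the block $c_i$ is
principal, and $O_p(H_i)\le[D_i,D_i]$. But $O_p(H_i)$ is central in $\cF_c$, while
$\tilde Z$ meets the derived subgroup of the defect group trivially. This is
impossible, so all $Z(H_i)$ are $p'$-groups.

Therefore $Z_H:=O_p(Z^\circ(\bH)^F)$ and the image of $\prod H_i$ generate a direct
product, which is normal in $\bH^F$ with abelian $p'$-quotient. By
Lemma~\ref{lem:Op}(c), $O_p(\cF_c)=Z_H\times\prod O_p(\cF_{c_i})$. By duality
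$|Z_H|\ge|\tilde Z|$. It follows that $O_p(\cF_c)=Z_H$, that
$\cF_{b_1}\cong\cF_c/Z_H$, and that each $D_i$ is trivial or non-abelian. Let
$D_1,\ldots,D_r$ be the non-trivial ones, and identify $T$ with their product.
\smallskip

\emph{Step 2: The factors.} We recall the structure of unipotent blocks from
\cite{BMM,CE94} and \cite[Lemma~4.16]{CE99}. The group $D_i$ has a unique maximal
abelian normal subgroup $A_i$. Its automiser $W_i$ is the relative Weyl group of the
cuspidal pair labelling $c_i$, acting as a reflection group on
$U_i=A_i[p]\cong\FF_p^{n_i}$. The quotient $D_i/A_i$ is a Sylow $p$-subgroup of $W_i$.
The block $c_i$ contains $k(W_i)$ unipotent characters, and unipotent characters
form basic sets \cite{GH91}. Thus
$$l(b_1)=\la:=\prod_{i=1}^rk(W_i)\qquad\text{and}\qquad m\ge p^{n_1+\cdots+n_r}.$$
As $p$ divides $|W_i|$, we have $n_i\ge p$, and $W_i$ is one of
$$\fS_{n_i+1}\ \ (p\nmid n_i+1),\qquad G(d,1,n_i),\quad G(d,2,n_i)\ \
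  (1<d\mid p-1),\qquad W(E_{n_i}).$$
In each case $k(W_i)\le k(p-1,n_i)$. So Lemma~\ref{lem:multi} gives
$\la\,(3(p-1))^r\le m$. By Lemma~\ref{lem:crit} it remains to prove that
$\eta\le(3(p-1))^r$.

The group $W_i^*=O^{p'}(W_i)$ is $\fA_{n_i+1}$, or
$C_d^{n_i-1}\rtimes\fA_{n_i}$, or the derived subgroup of $W(E_{n_i})$. It is
absolutely irreducible on $U_i$. We claim that $N_{\GL(U_i)}(W_i^*)/W_i^*$ embeds into
an abelian group $N_i$ of order $2(p-1)$ which has a quotient $C_2\times C_2$. For
$\fS_{n_i+1}$ and $W(E_{n_i})$ this holds because the normaliser is
$\FF_p^\times W_i$. In the other cases the normaliser preserves the eigenspaces of
$C_d^{n_i-1}$. So it is generated by $\fS_{n_i}$ and the diagonal matrices whose
entries all have the same $d$th power. Modulo $W_i^*$, the former give a group of
order $2$ and the latter a central group of order $p-1$. This proves the claim.
\smallskip

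\emph{Step 3: The automorphisms.} We apply Lemma~\ref{lem:inner} to $A=\prod A_i$,
the unique maximal abelian normal subgroup of $T$. By Lemma~\ref{lem:Op}(b), applied
in $\bH^F$ and in $L_1$, we have $O^{p'}(W)=\prod W_i^*$. So $\hat W$ permutes the
$U_i$. Let $\hat W_1$ be the kernel of this action. As $\hat W/W_0$ is solvable,
Lemma~\ref{lem:a(P)} gives
$$|\hat W:\hat W_1W_0|_{p'}\le\min\{r!,3^{r-1}\}.$$

In type $A$, the group $\Out(L)$ has a subnormal series with two cyclic factors and
at most one further factor, of order~$2$. In the other types it has one with a cyclic
factor and at most three further factors, of prime order. Consider the induced series
of the groups $O_0$ and $O/O_0$ of Lemma~\ref{lem:inner}. A factor of prime order
contributes to only one of them. So $\hat W/W_0$ has a subnormal series with at most
five cyclic factors, and all its subgroups are generated by five elements.

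Modulo a normal $p$-subgroup, $\hat W_1W_0/W_0$ is thus a five-generator section of
the abelian group $\prod N_i$, which has a quotient $C_2^{2r}$. Hence
$$|\hat W_1W_0:W_0|_{p'}\le(2(p-1))^r\min\{1,2^{5-2r}\}.$$
Altogether
$$\eta\le(p-1)^r\min\{2^r,2^{5-r}\}\min\{r!,3^{r-1}\}.$$
The product of the two minima equals $2,8,24,48$ for $r=1,2,3,4$, and is at most
$3^{r-1}$ for $r\ge5$. So it never exceeds $3^r$, as required.
\end{proof}

\subsection{The isolated $5$-blocks of $E_8(q)$}

\begin{prop}   \label{prop:E8}
 Let $L=E_8(q)$ and $p=5$. If $b$ is isolated, then $(L,b)$ is bounded.
\end{prop}

\begin{proof}
Let $b$ lie in the series of the isolated $5'$-element $s$, and put
$\bC=C_{\bG^*}(s)$. These blocks and their defect groups are determined in
\cite{En00} and \cite[\S6]{KM}; see also \cite[\S6.2]{Ma}. As $T$ is non-abelian, one
of the following holds:
\begin{enumerate}
 \item[(i)] $q\equiv\pm2\bmod5$ and $b$ is principal;
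 \item[(ii)] $q\equiv\pm1\bmod5$, and $T$ is an extension of the $5$-part $A$ of a
  maximal torus of order $(q\mp1)^8$ by a Sylow $5$-subgroup of its automiser $W$,
  which is the Weyl group of $\bC$.
\end{enumerate}
In (i) we have $l(b)=59$ by \cite[Table~3]{Ma}, and $m\ge5^4$. The field automorphisms
of order prime to $5$ centralise a subfield subgroup of index prime to~$5$. So
$\eta=1$ by (I2), and Lemma~\ref{lem:crit} applies.

In (ii) we have $m\ge5^8$. Elements of order $5$ in $W(E_8)$ have a Jordan block of
size at least $4$ on $A[5]$, so $A$ is characteristic and self-centralising in $T$.
The group $\hat W$ acts on $A[5]$ through $\FF_5^\times W(E_8)$, whose elements have
order at most $60$. As $\Out(L)$ is cyclic, so are $\hat W/W$ and $W/W_0$. Moreover
$W$ is generated by involutions. So $\eta\le120$, and by Lemma~\ref{lem:crit} it is
more than enough to show that $l(b)\le166$.

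For $s=1$ we have $l(b)=112$ by \cite[Table~3]{Ma}. For $s\ne1$ we use the argument
of Geck and Hiss \cite{GH91}. The prime $5$ is good for $\bC$ and does not divide
$|Z(\bC)|$. So any $5$-element $t\in\bC^F$ lies in the torus
$Z^\circ(C_{\bG^*}(st))$. The centraliser $\bK^*$ of this torus is an $F$-stable Levi
subgroup containing $C_{\bG^*}(st)$. Hence each character in $\cE(L,st)$ has the form
$\pm R_\bK^\bG(\hat t\psi)$, with $\psi\in\cE(\bK^F,s)$ and $\hat t$ linear of
$5$-power order. On $5$-regular elements it agrees with $\pm R_\bK^\bG(\psi)$, which
lies in the span of $\cE(L,s)$. So $l(b)\le|\cE(L,s)|=|\cE(\bC^F,1)|\le166$.
\end{proof}

\subsection{Principal blocks for $p\le3$} \label{sec:small}

\begin{prop}   \label{prop:small}
 If $p\le3$ and $b$ is principal, then $(L,b)$ is bounded.
\end{prop}

\begin{proof}
The linear characters of $L_1/L$ lie in distinct blocks, since their extensions of
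$p'$-order to $\tilde L$ lie in the series of distinct central $p'$-elements. For
each coset of $L$ in $L_1$, a suitable linear combination of these blocks is a
central unit supported on that coset. So diagonal automorphisms of $p'$-order are
inner on $b$.

Let $\Phi$ be the cyclic group of field automorphisms. Below we specify a
$p'$-subgroup $\Phi_0\le\Phi$ whose group of fixed points has $p'$-index in $L$, as
one sees from the order formulas. By (I2), $\Phi_0$ and the diagonal automorphisms of
$p'$-order generate a normal $p'$-subgroup $I_0$ of $\Out(L)$ whose elements are inner
on $b$. We take $I=X\cap I_0$ and put $\eta_0=|\Out(L):I_0|_{p'}$. It suffices to
show that $\eta_0\,l(b)\le m$. If $\eta_0=1$, this is (MR) for the principal block of
$S$, which holds by \cite[Thm.~4(d)]{MR}.

For $p=2$ take $\Phi_0=O_{2'}(\Phi)$. Then $\eta_0=1$ unless $S=D_4(q)$, where
$\eta_0=3$. In that case $l(b)\le4\cdot13$ by the proof of \cite[Thm.~6.7]{MR}, while
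a section $\PSL_2(q)^4$ shows that $m\ge2^8$.

Let $p=3$. If $S=\tw3D_4(q)$, or if $\bG$ is not of type $A$, $D$ or $E_6$, take
$\Phi_0=O_{3'}(\Phi)$. Since $\bar T$ is non-abelian, we get $\eta_0=1$ unless
$S=F_4(q)$ with $q$ even, where $\eta_0=2$. For the remaining groups let $\Phi_0$ be
the group of squares in $O_{3'}(\Phi)$. Then $\eta_0\le4$, and $\eta_0\le2$ unless $S$
is untwisted and $q\equiv1\bmod3$. We go through the cases.
\begin{itemize}
 \item In type $F_4$ and in adjoint type $E_6$, the unipotent $3$-blocks together
  have at most $37$ and $30$ simple modules, respectively \cite{GH97}. As $m\ge3^4$,
  this settles $F_4(q)$, and $E_6(\eps q)$ with $3\nmid q-\eps$. If $3\mid q-\eps$,
  then $l(b)\le90$, while a section $\PSL_3(\eps q)^3$ gives $m\ge3^6$.
 \item In type $D_n$, and for $\SL_n(\eps q)$ with $3\nmid q-\eps$, we have
  $l(b)=k(W)\le k(2,w)$ and $m\ge3^w$, where $W$ is a Weyl group of type $B_w$ or
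  $D_w$ with $w\ge3$. Here $\eta_0=4$ occurs only if $w\ge4$. Now $2k(2,3)=20<3^3$,
  and $4k(2,w)\le3^w$ for $w\ge4$.
 \item Let $L=\SL_n(\eps q)$ with $3\mid q-\eps$ and $n\ge4$. We take $l(b)$ from
  \cite[Thm.~5.11]{Ma}. If $3\nmid n$, then $4l(b)=4k(1,n)\le3^{n-1}\le m$. If
  $3\mid n$, then $l(b)=15$ for $n=6$ and $l(b)\le n\,k(1,n)$ for $n\ge9$. So
  $4l(b)\le3^{n-2}\le m$.
\end{itemize}

This leaves $L=\SL_3(\eps q)$ with $3\mid q-\eps$, where $m\ge9$. Here we enlarge
$I_0$ to the group of all field and graph-field automorphisms of $3'$-order which
centralise $Z(L)$. Its group of fixed points still has $3'$-index. The set $\Om$ has
five elements, three of which are permuted cyclically by the diagonal automorphisms.
A Hall $3'$-subgroup of $X/I$ has order at most~$2$. If it is non-trivial, it inverts
the diagonal automorphisms, and so interchanges two of these three characters. Hence
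$l(Y,\Om)\le7$ for all $Y\le X/I$, and $a(X/I)|\Om|\le10$. So $(X/I,\Om)$ is
$9$-bounded.
\end{proof}

\begin{proof}[Proof of Theorem~1]
By the classification of finite simple groups, Propositions~\ref{prop:alt},
\ref{prop:def} and \ref{prop:SL}--\ref{prop:small} cover all relevant pairs with
$p\ge5$, as well as all those with $b$ principal and $O_{p'}(L)=1$. So these pairs are
bounded, and the assertion follows from Theorem~\ref{thm:red}.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AKO} {\sc M. Aschbacher, R. Kessar, B. Oliver}, \emph{Fusion Systems in
 Algebra and Topology}. Cambridge University Press, 2011.

\bibitem{BDR} {\sc C. Bonnaf\'e, J.-F. Dat, R. Rouquier}, Derived categories and
 Deligne--Lusztig varieties II. \emph{Ann. of Math.} {\bf185} (2017), 609--670.

\bibitem{BR} {\sc C. Bonnaf\'e, R. Rouquier}, Cat\'egories d\'eriv\'ees et vari\'et\'es
 de Deligne--Lusztig. \emph{Publ. Math. IH\'ES} {\bf97} (2003), 1--59.

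\bibitem{Br} {\sc M. Brou\'e}, Les $\ell$-blocs des groupes $\GL(n,q)$ et
 $\mathrm{U}(n,q^2)$ et leurs structures locales. \emph{Ast\'erisque}
 {\bf133--134} (1986), 159--188.

\bibitem{BMM} {\sc M. Brou\'e, G. Malle, J. Michel}, Generic blocks of finite
 reductive groups. \emph{Ast\'erisque} {\bf212} (1993), 7--92.

\bibitem{BG} {\sc T. C. Burness, R. M. Guralnick}, Fixed point ratios for finite
 primitive groups and applications. \emph{Adv. Math.} {\bf411} (2022);
 arXiv:2112.03967.

\bibitem{CE94} {\sc M. Cabanes, M. Enguehard}, On unipotent blocks and their ordinary
 characters. \emph{Invent. Math.} {\bf117} (1994), 149--164.

\bibitem{CE99} {\sc M. Cabanes, M. Enguehard}, On blocks of finite reductive groups
 and twisted induction. \emph{Adv. Math.} {\bf145} (1999), 189--229.

\bibitem{Atlas} {\sc J. H. Conway, R. T. Curtis, S. P. Norton, R. A. Parker,
 R. A. Wilson}, \emph{Atlas of Finite Groups}. Clarendon Press, 1985.

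\bibitem{Da} {\sc E. C. Dade}, Block extensions. \emph{Illinois J. Math.} {\bf17}
 (1973), 198--272.

\bibitem{DM} {\sc J. D. Dixon, B. Mortimer}, \emph{Permutation Groups}. Springer, 1996.

\bibitem{En00} {\sc M. Enguehard}, Sur les $l$-blocs unipotents des groupes r\'eductifs
 finis quand $l$ est mauvais. \emph{J. Algebra} {\bf230} (2000), 334--377.

\bibitem{En08} {\sc M. Enguehard}, Vers une d\'ecomposition de Jordan des blocs des
 groupes r\'eductifs finis. \emph{J. Algebra} {\bf319} (2008), 1035--1115. Revised
 English version: arXiv:1312.0106, Theorem~1.4.

\bibitem{FG} {\sc J. Fulman, R. Guralnick}, Bounds on the number and sizes of conjugacy
 classes in finite Chevalley groups with applications to derangements.
 \emph{Trans. Amer. Math. Soc.} {\bf364} (2012), 3023--3070.

\bibitem{GM} {\sc M. Garonzi, A. Mar\'oti}, On the number of conjugacy classes of a
 permutation group. \emph{J. Combin. Theory Ser. A} {\bf133} (2015), 251--260.

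\bibitem{GG} {\sc D. Garzoni, N. Gill}, On the number of conjugacy classes of a
 primitive permutation group with nonabelian socle. arXiv:2012.05547.

\bibitem{GH91} {\sc M. Geck, G. Hiss}, Basic sets of Brauer characters of finite groups
 of Lie type. \emph{J. reine angew. Math.} {\bf418} (1991), 173--188. Part II, by
 M.~Geck: \emph{J. London Math. Soc.} {\bf47} (1993), 255--268.

\bibitem{GH97} {\sc M. Geck, G. Hiss}, Modular representations of finite groups of Lie
 type in non-defining characteristic. In: \emph{Finite Reductive Groups}, Progr.
 Math. 141, Birkh\"auser, 1997, 195--249.

\bibitem{GMRS} {\sc D. Gluck, K. Magaard, U. Riese, P. Schmid}, The solution of the
 $k(GV)$-problem. \emph{J. Algebra} {\bf279} (2004), 694--719.

\bibitem{GuM} {\sc R. M. Guralnick, A. Mar\'oti}, On the non-coprime $k(GV)$ problem.
 arXiv:1305.2725.

\bibitem{Ho1} {\sc R. Hollenbach}, On $e$-cuspidal pairs of finite groups of
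 exceptional Lie type. arXiv:1905.10754.

\bibitem{Ho2} {\sc R. Hollenbach}, Bounds on the number of simple modules in blocks of
 finite groups of Lie type. arXiv:1907.10353.

\bibitem{HMM} {\sc N. N. Hung, A. Mar\'oti, J. Mart\'inez Madrid}, Wreath products and
 the non-coprime $k(GV)$ problem. arXiv:2412.20208.

\bibitem{Ke} {\sc T. M. Keller}, Fixed conjugacy classes of normal subgroups and the
 $k(GV)$-problem. arXiv:math/0504574.

\bibitem{KM} {\sc R. Kessar, G. Malle}, Quasi-isolated blocks and Brauer's height zero
 conjecture. \emph{Ann. of Math.} {\bf178} (2013), 321--384.

\bibitem{KS} {\sc R. Kessar, R. Stancu}, A reduction theorem for fusion systems of
 blocks. \emph{J. Algebra} {\bf319} (2008), 806--823.

\bibitem{KL} {\sc P. Kleidman, M. Liebeck}, \emph{The Subgroup Structure of the Finite
 Classical Groups}. Cambridge University Press, 1990.

\bibitem{Ku} {\sc B. K\"ulshammer}, Morita equivalent blocks in Clifford theory of
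 finite groups. \emph{Ast\'erisque} {\bf181--182} (1990), 209--215.

\bibitem{KP} {\sc B. K\"ulshammer, L. Puig}, Extensions of nilpotent blocks.
 \emph{Invent. Math.} {\bf102} (1990), 17--71.

\bibitem{LS} {\sc M. W. Liebeck, J. Saxl}, Minimal degrees of primitive permutation
 groups, with an application to monodromy groups of covers of Riemann surfaces.
 \emph{Proc. London Math. Soc.} {\bf63} (1991), 266--314.

\bibitem{Ma} {\sc G. Malle}, On the number of characters in blocks of quasi-simple
 groups. arXiv preprint, April 2018.

\bibitem{MR} {\sc G. Malle, G. R. Robinson}, On the number of simple modules in a block
 of a finite group. \emph{J. Algebra} {\bf475} (2017), 423--438; arXiv:1512.05991.

\bibitem{Mar} {\sc A. Mar\'oti}, On the orders of primitive groups. \emph{J. Algebra}
 {\bf258} (2002), 631--640.

\bibitem{Mu} {\sc M. Murai}, On blocks of normal subgroups of finite groups.
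 \emph{Osaka J. Math.} {\bf50} (2013), 1007--1020.

\bibitem{Ol84} {\sc J. B. Olsson}, On the number of characters in blocks of finite
 general linear, unitary and symmetric groups. \emph{Math. Z.} {\bf186} (1984), 41--47.

\bibitem{OAI} {\sc OpenAI}, The Blockwise Alperin Weight Conjecture. Preprint,
 September 2026, \texttt{github.com/openai/math}.

\end{thebibliography}

\end{document}
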